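\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
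\newcommand{\wo}{\widetilde{\omega}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\nn}[1]{|\!|\!| #1|\!|\!|}
\allowdisplaybreaks

\title[Prethermalization for locally perturbed lattice systems]{Prethermalization and the golden rule for locally perturbed quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider an isolated quantum spin system on $\Z^d$ with an arbitrary translation invariant interaction of finite range. Each site has many additional internal levels, and each bond is perturbed by a Gaussian Wigner matrix of strength $\lambda$. The thermodynamic limit is taken at fixed $\lambda$. We prove that generalized Gibbs ensembles survive for all times $t\ll\lambda^{-2}$, and that the state is close to a mixture of Gibbs states at most large kinetic times, at every temperature. If the perturbation breaks a conservation law only weakly, we show that the system moves through generalized Gibbs states according to the nonlinear golden rule equation predicted by Mallayya, Rigol and De Roeck. No ergodicity or decay of time correlations is assumed for the spin dynamics. The proof rests on an $H$-theorem that is uniform in the volume.
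\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Suppose that a Hamiltonian $H_0$ has a conserved charge which is destroyed in
\begin{equation}\label{eq:H}
H_\lambda=H_0+\lambda V,\qquad \lambda\ll1 .
\end{equation}
The system is then expected to stay near a generalized Gibbs ensemble (GGE) for a long time, and to reach true equilibrium only on the time scale given by Fermi's golden rule. This scenario is called \emph{prethermalization}.

Erd\H{o}s, Henheik, Reker and Riabov \cite{EHRR} established it when $V$ is one Wigner matrix acting on the whole Hilbert space. They determined when the relaxation formula
\begin{equation}\label{eq:linear}
\langle A\rangle_{\lambda,t}\approx\langle A\rangle_{\rm th}+\ee^{-2\alpha\lambda^2t}\big[\langle A\rangle_{0,t}-\langle A\rangle_{\rm th}\big]
\end{equation}
from the physics literature \cite{DR} is valid. Much finer information on such deformed Wigner matrices is now available \cite{CEH}. These perturbations, however, are neither local nor extensive. A single transition erases the memory of the entire system, which is why \eqref{eq:linear} is linear.

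In a physical many-body system $V$ is a sum of local terms. Transitions occur at a positive rate per unit volume, and their rates depend on the state that they are changing. For this situation Mallayya, Rigol and De Roeck \cite{MRD} predicted that the state remains a GGE, whose energy density $e$ and charge density $q$ obey, in the rescaled time $\theta$, the \emph{autonomous equation}
\begin{equation}\label{eq:MRD}
\partial_\theta q=\mathfrak d(e,q),\qquad \partial_\theta e=0 .
\end{equation}
The drift $\mathfrak d$ is the golden rule rate computed in the current GGE; see also \cite{LLR} for open systems.

We are not aware of a proof of \eqref{eq:MRD} for an isolated, interacting and local Hamiltonian. Lieb--Robinson bounds compare the two dynamics only for $t\ll\lambda^{-1/(d+1)}$, see e.g.\ \cite{AHLT}. Normal forms \cite{ADHH} give very long lifetimes when resonances are absent, but no relaxation. Kinetic damping was recently derived for weakly interacting fermions \cite{MNST}, where $H_0$ is free. The weak coupling limit of Davies \cite{Davies} concerns a finite system. Local Lindblad approximations for large open systems appear in \cite{NR,SNMU}, and \cite{IM} controls them for long times under an additional dynamical assumption. Lattices with large random matrices on the bonds have been studied by physicists \cite{ML,CH}. The closest work is that of Chalker and Hahn \cite{CH}, who obtain a classical master equation for the energy when the sites interact only through the weak random couplings.

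In this paper we keep the Wigner perturbation of \cite{EHRR}, but place one on every bond of a lattice, and we let $H_0$ contain an \emph{arbitrary} quantum spin interaction of order one. Our idealization is that each site carries, besides its spin, $n$ internal levels, and that $n\to\infty$ first. This is the local counterpart of the large matrix limit in \cite{EHRR}. The internal levels have a finite heat capacity, and their temperature is not imposed from outside.

\subsection{Description of the main results}
All results hold for the infinite lattice in any dimension.
\begin{itemize}
\item[Thm.~\ref{thm:main}:] Every local conserved charge of the spin interaction, and every GGE built from such charges in its uniqueness region, survives for $t\ll\lambda^{-2}$. For $t\gg\lambda^{-2}$ the state is, at most times, close to a mixture of Gibbs states. The second statement holds for every translation invariant initial spin state, also in the presence of phase transitions.
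\item[Thm.~\ref{thm:MRD}:] If the charge violating part of $V$ is weaker by a factor $\varepsilon\ll1$, then a GGE in the one-phase region evolves according to \eqref{eq:MRD} on the time scale $(\lambda\varepsilon)^{-2}$.
\end{itemize}
For example, the energy current of the interacting XXZ chain has a lifetime of order exactly $\lambda^{-2}$ under our perturbation (Section~\ref{sec:ex}).

\subsection{Outline of the paper}
The results are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}. Since nothing is known about the spin dynamics at long times, we never compare the true evolution with an approximate one over a kinetic time. We follow the entropy of the true state instead, in four steps.

First, the partial trace of the full propagator over one internal space decays in time, whatever the rest of the system does. Second, we dress the state by switching the perturbation off slowly. The dressed state obeys a Lindblad equation, also when tested on nonlocal observables that depend only mildly on each site. Third, we regularize the state so that its logarithm is such an observable, simultaneously in many Heisenberg frames. This avoids losing the volume of a light cone, and it gives an $H$-theorem. Fourth, vanishing entropy production forces the KMS condition.

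Several ideas are borrowed. The use of specific entropy production goes back to Holley \cite{Holley}; for quantum Gibbs samplers it was related to approximate detailed balance in \cite{BCV}. Theorem~\ref{thm:MRD} uses Yau's relative entropy method \cite{Yau}, and the charge conserving part of $V$ plays the role of the weak noise in \cite{OVY}. Our regularity condition is modelled on the quantum Lipschitz constant of \cite{DMTL}, and bounding such constants for logarithms by operator monotonicity is familiar from that theory. The fourth step is related to the stability condition of \cite{HKT} and to the theory of the chemical potential \cite{AHKT}. Standard facts and two auxiliary proofs are collected in Appendix~\ref{app}.

\subsection{Notation}
We write $f\lesssim g$ or $f=\cO(g)$ if $|f|\le Cg$ with $C$ independent of $\lambda,\varepsilon,n,L$ and time. The normalized trace is $\av{\cdot}$, and $\gamma$ is the standard Gaussian measure or its density. A \emph{bond} $b=\{x,x'\}$ is a pair of neighboring sites. For a configuration $E$ of real numbers we set $E_b:=E_x+E_{x'}$. The translate of a local operator $A$ by $x$ is $A_x$.

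\section{Main Results}\label{sec:main}
\subsection{Assumptions}
Each site of $\Lambda=(\Z/L\Z)^d$ carries the space $\C^D\otimes\C^n$. We call the first factor the \emph{spin} and the second the \emph{internal space}. The numbers $d$ and $D$ are fixed.

\begin{assumption}[$H_0$ and its charge]\label{ass:H0}
We have
\[
H_0=H_S+\sum_{x\in\Lambda}h_x,\qquad H_S=\sum_{x\in\Lambda}\Phi_x .
\]
Here $\Phi$ is any self-adjoint operator on finitely many spins, and $h$ is a real diagonal matrix on $\C^n$ with $\av{\ee^{zh}}\to\ee^{z^2/2}$ as $n\to\infty$ for all $z\in\R$. Moreover, $\Phi$ commutes with $Q=\sum_x\fq_x$, where $\fq$ is a self-adjoint operator on $\C^D$ with spectrum $\{0,1,\dots,q_{\max}\}$. The case $\fq=0$ is allowed.
\end{assumption}
The Gaussian density of states is the usual one for a many-body spectrum. An example is $h=k^{-1/2}\sum_{j\le k}\sigma^3_j$ with $n=2^k$.

\begin{assumption}[Perturbation]\label{ass:V}
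Let $W_b$ be independent GUE matrices acting on the two sites of the bond $b$, with $\E W_b^2=1$. Write $W_b=W_b^\parallel+W_b^\perp$, where $W_b^\parallel$ is the block diagonal part with respect to $Q$. For some $0<\varepsilon\le1$,
\[
V=\sum_bV_b,\qquad V_b=W_b^\parallel+\varepsilon W_b^\perp .
\]
\end{assumption}
For $\varepsilon=1$ this is simply a random nearest neighbor interaction. Let $i,j$ run through a product basis of charge eigenvectors for the two spins of $b$. For $a=(i,j)$ put $\bar a=(j,i)$ and $O_a=D^{-1}|i\rangle\langle j|$, and define $m_a$ by $[Q,O_a]=m_aO_a$. Then
\begin{equation}\label{eq:letters}
V_b=\sum_a\varepsilon_a\,O_a\otimes w_{b,a},\qquad w_{b,\bar a}=w_{b,a}^*,\qquad \E\,w_{b,a}Xw_{b,a'}^*=\delta_{aa'}\av{X}_b
\end{equation}
for deterministic $X$. Here $\varepsilon_a=1$ if $m_a=0$ and $\varepsilon_a=\varepsilon$ otherwise, and $\av{\cdot}_b$, $\av{\cdot}_x$ are the normalized partial traces over the internal spaces of $b$ and $x$. We call the matrices $w_{b,a}$ \emph{letters}. When no bond is specified, $a$ also labels one of the $d$ bonds leaving the origin in a positive direction.

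\begin{assumption}[Initial state]\label{ass:P}
The initial density matrix is $P=P_S\otimes\bigotimes_xf(h_x)/\Tr f(h)$. The spin states $P_S$ are translation invariant, independent of $n$, and converge locally to a state $\varphi$ as $L\to\infty$. The function $f$ is continuous, $0\le f(E)\le C\ee^{C|E|}$ and $\int f\,\rd\gamma=1$.
\end{assumption}

A \emph{local observable} is a bounded continuous function $A(E)$ of finitely many internal energies, with values in the operators on finitely many spins. It acts as $A((h_x)_x)$. \emph{Observables} are norm limits of these. A \emph{state} is a consistent family of normalized positive matrix-valued measures, and $\operatorname{dist}$ is a bounded metric for local weak convergence. Our object of study is the translation invariant state
\begin{equation}\label{eq:state}
\omega_t(A):=\lim_{L\to\infty}\lim_{n\to\infty}\E\,\Tr\big[\ee^{-\ii tH_\lambda}P\ee^{\ii tH_\lambda}A\big].
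\end{equation}
The limits exist, see Appendix~\ref{app:wick}. The unperturbed evolution is $\alpha_t(X)=\ee^{\ii tH_0}X\ee^{-\ii tH_0}$; on observables it acts through $H_S$ alone. The energy density is $\fe=\Phi+E_0$.

\begin{definition}[Gibbs states]
For $\beta,\mu\in\R$, a \emph{$(\beta,\mu)$-Gibbs state} is the product of a translation invariant equilibrium state of the interaction $\beta\Phi-\mu\fq$ with independent $\mathcal N(-\beta,1)$ distributed internal energies. For $\mu=\pm\infty$ the spins are instead confined to the top or bottom eigenspace of $\fq$, and are in equilibrium for $\beta\Phi$ there. We write $\cG_Q$ for the set of all mixtures of such states, and $\cG$ for the mixtures with $\mu=0$.
\end{definition}

\subsection{Prethermalization and thermalization}
A self-adjoint local spin operator $A$ is a \emph{conserved density} if $\sum_xA_x$ commutes with $H_S$ for all large $L$.

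\begin{theorem}[Lifetime of prethermal states]\label{thm:main}
There is $c_0=c_0(d)>0$ such that the following holds under Assumptions~\ref{ass:H0}--\ref{ass:P}, for small $\lambda$ and uniformly in $\varepsilon$.
\begin{itemize}
\item[(a)] \emph{[Prethermal regime]} For every conserved density $A$ and all $t\ge0$,
\begin{equation}\label{eq:plateau}
|\omega_t(A)-\varphi(A)|\le C_A\lambda^2t,\qquad |\omega_t(\fq)-\varphi(\fq)|\lesssim\lambda^2\varepsilon^2t,\qquad|\omega_t(\fe)-\omega_0(\fe)|\lesssim\lambda .
\end{equation}
If $\varphi$ is the only translation invariant equilibrium state of a conserved density, then the spin marginal of $\omega_t$ converges to $\varphi$ as $\lambda\to0$ and $\lambda^2t\to0$.
\item[(b)] \emph{[Thermal regime]} Let $\lambda\to0$ and $T\to\infty$ with $T\le\lambda^{-c_0}$. Then
\begin{equation}\label{eq:therm}
\frac1T\int_0^T\operatorname{dist}\big(\omega_{\tau/\lambda^2},\cG_Q\big)\,\rd\tau\longrightarrow0 .
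\end{equation}
If also $\varepsilon^2T\to\infty$, in particular if $\varepsilon=1$, then \eqref{eq:therm} holds with $\cG$ in place of $\cG_Q$.
\end{itemize}
\end{theorem}
For small $\varepsilon$, every initial state thus relaxes in two steps. It approaches $\cG_Q$ on the scale $\lambda^{-2}$ with its charge unchanged, and it approaches $\cG$ on the scale $(\lambda\varepsilon)^{-2}$.

\subsection{The autonomous equation}
To describe the second step we need a static condition. For a $(\beta,\mu)$-Gibbs state $\omega_{\beta,\mu}$, define the golden rule rates
\begin{equation}\label{eq:rates}
r_a:=\int_\R\ee^{-2v^2-2\ii\beta v}\,\omega_{\beta,\mu}\big(\alpha_v(O_a^*)O_a\big)\,\rd v .
\end{equation}

\begin{definition}[One-phase region]\label{def:one}
An open set of parameters $(\beta,\mu)\in\R^2$ is a \emph{one-phase region} if on this set $\omega_{\beta,\mu}$ is unique, the functions $e=\omega_{\beta,\mu}(\fe)$, $q=\omega_{\beta,\mu}(\fq)$ and $r_a$ are $C^2$, and $\partial_\mu q>0$.
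\end{definition}
For $\fq\ne0$ these properties hold at small $|\beta|$ and bounded $\mu$ by the high temperature expansion \cite{BR}. In $d=1$ they hold on all of $\R^2$ by Araki's analyticity and clustering results \cite{Araki}.\footnote{If $\partial_\mu q$ vanished, then by Cauchy--Schwarz so would the $\mu$-derivative of the expectation of every well localized operator. This contradicts the KMS identity \eqref{eq:KMSmu} with $X=X_+^*$.}

The pressure equals that of the spins plus $\beta^2/2$, so its Hessian is positive definite in a one-phase region. Hence $(\beta,\mu)\mapsto(e,q)$ is a $C^2$ diffeomorphism onto an open set $\mathcal U$. By the spectral theorem $r_a>0$. The KMS condition and the substitution $v\to-v-\ii\beta$ give $r_{\bar a}=\ee^{\mu m_a}r_a$. On $\mathcal U$ we define
\begin{equation}\label{eq:drift}
\mathfrak d(e,q):=\sum_am_ar_a=-\sum_{a:\,m_a>0}m_a\big(\ee^{\mu m_a}-1\big)r_a .
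\end{equation}
This is the drift of \cite{MRD}, because $r_a$ is the time integral of the autocorrelation of $O_a\otimes w_{b,a}$ under $H_0$ in the state $\omega_{\beta,\mu}$.

\begin{theorem}[Golden rule equation]\label{thm:MRD}
Under Assumptions~\ref{ass:H0}--\ref{ass:P}, let $\omega_0$ be a Gibbs state in a one-phase region, with densities $(e_0,q_0)$. Let $q(\theta)$, $0\le\theta<\Theta$, be the maximal solution of
\[
q'=\mathfrak d(e_0,q),\qquad q(0)=q_0,\qquad (e_0,q(\theta))\in\mathcal U,
\]
and let $\beta(\theta),\mu(\theta)$ be the corresponding parameters. If $\lambda,\varepsilon\to0$ with $\varepsilon\ge\lambda^{c_0/3}$, then
\begin{equation}\label{eq:conv}
\omega_{\theta/(\lambda\varepsilon)^2}(A)\longrightarrow\omega_{\beta(\theta),\mu(\theta)}(A)
\end{equation}
for every $0\le\theta<\Theta$ and every local spin operator $A$.
\end{theorem}
By \eqref{eq:drift}, the drift has the sign of $-\mu$, and $\mu$ increases with $q$ at fixed $e$. Suppose that $\mathcal U$ contains the segment from $(e_0,q_0)$ to a point $(e_0,q_*)$ with $\mu=0$, as is always the case in $d=1$. Then $\Theta=\infty$, and the right-hand side of \eqref{eq:conv} tends to the thermal value as $\theta\to\infty$.

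\begin{remark}
(i) If each $W_b$ is conditioned on $\|W_b\|\le3$, the Lieb--Robinson bound is uniform in $n$ and the limits in \eqref{eq:state} commute. The results then describe infinite lattices with a finite local dimension, large in terms of $\lambda$.

(ii) For general initial states we do not prove that the mixture in Theorem~\ref{thm:main}~(b) has a single temperature. An arbitrary $H_S$ might create temperature domains on scales that diverge with $\lambda^{-1}$. Theorem~\ref{thm:MRD} excludes this when the initial state is a GGE. Deterministic perturbations, and $n$ fixed as $\lambda\to0$, are not treated.
\end{remark}

\subsection{Examples}\label{sec:ex}
\subsubsection{The XXZ chain}
Let $d=1$, $\Phi=\sigma^1_0\sigma^1_1+\sigma^2_0\sigma^2_1+\Delta\sigma^3_0\sigma^3_1$ and $\fq=(1+\sigma^3)/2$. The energy current $j=\ii[\Phi_0,\Phi_1]$ is a conserved density \cite{ZNP}. Gibbs states are unique in $d=1$ and hence reflection symmetric, so $j$ vanishes on $\cG_Q$. By Theorem~\ref{thm:main}, any initial current persists for $t\ll\lambda^{-2}$ and has disappeared at most times $t\gg\lambda^{-2}$ in the range considered. Theorem~\ref{thm:MRD} gives the relaxation of the magnetization for every $\Delta$ and every temperature.

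\subsubsection{Spins in a field}
For $D=2$, $\fq=(1+\sigma^3)/2$ and $H_S=JQ$ we have $\beta=Jq-e$, and
\[
\mathfrak d(e,q)=\frac d4\sqrt{\frac\pi2}\sum_{k,l=0}^2\binom2k\binom2l\,q^l(1-q)^{2-l}\,(k-l)\,\ee^{-(2\beta+J(k-l))^2/8}.
\]
For $J=0$ this equals $-d\sqrt{2\pi}\,\ee^{-e^2/2}(q-\frac12)$, and the relaxation is exponential as in \eqref{eq:linear}. For $J\ne0$ the drift is not affine in $q$. So \eqref{eq:linear} does not extend to local perturbations, even for this simple $H_0$.

\section{Proofs}\label{sec:proofs}
We carry out the four steps in Sections~\ref{sec:1}--\ref{sec:4}, and conclude in Sections~\ref{sec:5} and \ref{sec:6}.

\subsection{Step (i): Decay of partial traces}\label{sec:1}
Fix $L$. For a sequence $X=X(n)$ of random matrices set
\[
\|X\|_{L^p}:=\big(\E\av{|X|^p}\big)^{1/p},\qquad \nn{X}:=\sup_{p<\infty}\limsup_{n\to\infty}\|X\|_{L^p}.
\]
All sequences below are bounded in each $L^p$, locally uniformly in the time variables. The seminorm $\nn{\cdot}$ is submultiplicative, is contracted by partial traces and partial expectations, and passes under time integrals by Fatou's lemma. Observables satisfy $\nn A\le\|A\|$ and letters satisfy $\nn w\lesssim1$. The density of $P$ with respect to $\av{\cdot}$ has $L^1$ norm one and is bounded in $L^2$. By interpolation, $\limsup_n|\E\Tr[UPU^*X]|\le\nn X$ for any random unitaries $U$. Matrix identities are understood up to terms of seminorm zero.

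Let $\|A\|_\eta$ be the supremum of $\|A(E)\|$ when any one energy is continued analytically to $|\Im E_x|\le\eta$, the others being real. For a continuous $g:[0,\infty)\to[0,1]$, let $U(t,t')$ be the propagator of $H_0+\lambda g(t)V$. Gaussian integration by parts replaces a letter $w_{b,a}$ by an independent copy $\widetilde w_{b,a}$, and differentiates everything else in the direction of the corresponding copy $\widetilde V_b$. We use it together with
\begin{equation}\label{eq:ibp}
\begin{gathered}
\partial_{\widetilde V_b}U(t,t')=-\ii\lambda\int_{t'}^tg(t_1)U(t,t_1)\widetilde V_bU(t_1,t')\,\rd t_1,\\
\widetilde\E\,\widetilde w_{b,a}X\widetilde V_b=\varepsilon_a\av{X}_bO_a^* .
\end{gathered}
\end{equation}

\begin{proposition}[Decay of partial traces]\label{prop:decay}
Let $0<\eta\le1$ and let $\lambda^2/\eta$ be small enough. For all observables $A,A'$, letters $w$ and sites $x$, uniformly in $L$, $t$ and $g$,
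\begin{align}
\int_0^t\ee^{\eta(t-t')/2}\,\nn{\av{AU(t,t')}_x}\,\rd t'&\lesssim\eta^{-1}\|A\|_\eta,\label{eq:dec1}\\
\int_0^t\ee^{\eta(t-t')/2}\,\nn{\av{AwA'U(t,t')}_x}\,\rd t'&\lesssim\eta^{-2}\|A\|_\eta\|A'\|_\eta.\label{eq:dec2}
\end{align}
\end{proposition}
\begin{proof}
Let $\E_x$ be the expectation over the bonds containing $x$. Call a matrix \emph{inert} if it does not depend on these bonds and acts trivially on the internal space of $x$. If we delete these bonds, the propagator becomes $U_0(t,t')$, an inert unitary times $\ee^{-\ii(t-t')h_x}$. By Lemma~\ref{lem:conc}, partial traces $\av{\cdot}_x$ may be replaced by their $\E_x$-expectations. Duhamel's formula and \eqref{eq:ibp} therefore give, for $\overline U:=\E_xU$,
\begin{equation}\label{eq:dyson}
\overline U(t,t')=U_0(t,t')-\lambda^2\iint_{t'<t_2<t_1<t}U_0(t,t_1)\Sigma(t_1,t_2)\overline U(t_2,t')\,\rd t_1\rd t_2,
\end{equation}
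with the inert kernel
\[
\Sigma(t_1,t_2)=g(t_1)g(t_2)\sum_{b\ni x}\sum_a\varepsilon_a^2O_a\av{\overline U(t_1,t_2)}_bO_a^* .
\]
Note that $\nn{\Sigma(t_1,t_2)}\lesssim\nn{\av{U(t_1,t_2)}_x}\le1$, so the iteration of \eqref{eq:dyson} converges. The integrand of its $k$-th term is an inert product of unitaries and $k$ kernels, times $\ee^{-\ii vh_x}$, where $v$ is the total length of the $k+1$ intervals governed by $U_0$. For inert $Z$,
\[
\nn{\av{AZA'\ee^{-\ii vh_x}}_x}\le2\ee^{-\eta v}\|A\|_\eta\nn Z\|A'\|_\eta .
\]
Indeed, the trace over $x$ converges to a Gaussian integral in $E_x$, whose contour we shift by $-\ii\eta$. Put
\[
F(T):=\sup_t\int_{(t-T)_+}^t\ee^{(t-t')/2}\nn{\av{U(t,t')}_x}\,\rd t' .
\]
In the $k$-th term we fix the $k+1$ free lengths and integrate over the lengths of the kernels, starting from the earliest. This gives at most $(C\lambda^2F(T))^k$. The free lengths with sum $v$ have volume $v^k/k!$. Hence
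\begin{multline}\label{eq:boot}
\int_{(t-T)_+}^t\ee^{\eta(t-t')/2}\nn{\av{AZA'U(t,t')}_x}\,\rd t'\\
\le2\|A\|_\eta\nn Z\|A'\|_\eta\int_0^\infty\ee^{-\eta v/2+C\lambda^2F(T)v}\,\rd v .
\end{multline}
For $A=Z=A'=1$ and $\eta=1$, this shows that $C\lambda^2F(T)\le1/4$ implies $F(T)\le8$. Since $F$ is continuous and $F(0)=0$, we get $F\le8$. Now \eqref{eq:boot} gives \eqref{eq:dec1}. It also gives \eqref{eq:dec2} if the bond of $w$ does not contain $x$, since $w$ is then inert. If $w=w_{b,a}$ with $b\ni x$, another integration by parts yields
\[
\av{AwA'U(t,t')}_x=-\ii\lambda\varepsilon_a\int_{t'}^tg(t_1)\av{AZ(t_1)U(t_1,t')}_x\,\rd t_1,
\]
where $Z(t_1)=\av{A'\overline U(t,t_1)}_bO_a^*$ is inert. We integrate in $t'$ by \eqref{eq:boot}, and then in $t_1$ by \eqref{eq:dec1}.
\end{proof}

We use the proposition as follows. Let $P(t)=U(t,0)PU(t,0)^*$ and $X=Aw_{b,a}X'$, where $X'$ is an observable or has the form $A'wA''$. Integrate by parts in $w_{b,a}$. Besides the possible pairing with $w$, the expectation $\E\Tr[P(t)X]$ is then given by
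\begin{equation}\label{eq:memory}
\ii\lambda\int_0^tg(t')\,\E\widetilde\E\,\Tr\Big[P(t)\big[U(t,t')\widetilde V_bU(t,t')^*,\,A\widetilde w_{b,a}X'\big]\Big]\rd t' .
\end{equation}
The two terms of the commutator contain $\varepsilon_a\av{A^*U(t,t')}_b^*$ and $\varepsilon_a\av{X'U(t,t')}_b$, respectively. So the integrand obeys the bounds of Proposition~\ref{prop:decay}.

\begin{proof}[Proof of \eqref{eq:plateau}]
Take $g=1$. The averaged state on the torus is translation invariant, so $H_0$ does not contribute to the time derivative of a conserved density. Each of the finitely many terms $\lambda[V_b,A]$ contributes $\cO(\lambda^2)$ by \eqref{eq:memory} and \eqref{eq:dec1} with $\eta=1$. This also applies to $A=\ee^{\ii kE_0}$. For the charge we use $Q/|\Lambda|$. Only letters with $m_a\ne0$ occur in $[V_b,Q]$, and we gain $\varepsilon^2$.

The relative entropy of $P(t)$ with respect to the normalized trace is constant in time and at most $C|\Lambda|$. The entropy inequality and translation invariance give, for $k,R>0$,
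\begin{equation}\label{eq:UI}
\limsup_{n\to\infty}\E\Tr\big[P(t)(|h_x|-R)_+\big]\le k^{-1}\Big(C+\log\int\ee^{k(|E|-R)_+}\,\gamma(\rd E)\Big).
\end{equation}
Thus the internal energies are uniformly integrable, uniformly in all parameters. In particular, our states form a relatively compact family on which the expectation of $\fe$ is continuous. The last bound in \eqref{eq:plateau} follows from the conservation of $H_\lambda$ and $\nn{V_b}\lesssim1$.
\end{proof}

\subsection{Step (ii): A Lindblad equation for the dressed state}\label{sec:2}
We fix the scales
\[
s=\lambda^{-\kappa},\qquad\delta=s^{-1/3},\qquad c_0=\kappa/7,
\]
and a cube $B$ of side $\lceil\lambda^{-3}\rceil$. All exponents $C$ in powers $s^C$ below depend only on $d$, and $\kappa>0$ is so small that $\lambda s^C\le\delta$ for each of them. Let $H_B$ be the sum of the terms $\Phi_x$ supported in $B$, and $\alpha^B$ its dynamics. A bond in $B$ is \emph{interior} if its distance to the complement of $B$ exceeds $s^3$. For operators near an interior bond and times up to $2s^2$, the Lieb--Robinson bound \eqref{eq:LR} allows us to exchange $\alpha$ and $\alpha^B$ with an error $\cO(\ee^{-s})$, which is negligible throughout. Set
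\[
\psi(u):=\sqrt{2/s}\,\sin(\pi u/s)\,\mathbf 1_{[0,s]}(u),\qquad\chi(u):=\Big(\int_u^\infty\psi^2\Big)^{1/2}.
\]
Then $\chi$ decreases from $1$ to $0$ on $[0,s]$, $|\chi'|\lesssim1/s$, and $-2\chi\chi'=\psi^2$. For $t\ge-s$, let $U$ be the propagator with $g=\chi(\cdot-t)$ and define the \emph{dressed state} by
\[
\langle X\rangle_t:=\E\Tr\big[U(t+s,0)PU(t+s,0)^*\alpha_{-s}(X)\big],\qquad\wo_t(A):=\lim_{L\to\infty}\lim_{n\to\infty}\langle A\rangle_t .
\]
We have $\wo_{-s}=\omega_0\circ\alpha_{-s}$. For local $A$, $t\ge0$ and $0\le u\le s$, Duhamel's formula and \eqref{eq:LR} give
\begin{equation}\label{eq:undress}
|\wo_t(\alpha_uA)-\omega_{t+u}(A)|\le C_A\lambda s^{d+1},
\end{equation}
because both terms are that close to $\omega_t(\alpha_uA)$.

\begin{definition}\label{def:reg}
An observable $A$ supported in $B$ is \emph{$M$-regular} if
\begin{itemize}
\item[(i)] for each $x\in B$ there is an observable $A^x$ not involving the site $x$ with $\|A-A^x\|_\delta\le M$;
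\item[(ii)] $\|[A,\alpha_u^B(O)]\|_\delta\le M\|O\|$ for all single spin operators $O$ and all $0\le u\le s$.
\end{itemize}
\end{definition}

Given a bond $b\subset B$, let $E'$ denote a configuration that agrees with $E$ outside $b$, and put $\xi:=E_b'-E_b$. For a density $\rho$ of the two new energies, possibly signed, we define
\begin{equation}\label{eq:Lind}
\cL_b^\rho A(E):=\sum_a\varepsilon_a^2\int\rho(\rd E')\Big(L_a^*A(E')L_a-\tfrac12\big\{L_a^*L_a,A(E)\big\}\Big)+\ii\big[G^\rho(E),A(E)\big],
\end{equation}
where
\begin{align*}
L_a&=L_a(E,E'):=\int\psi(u)\ee^{\ii u\xi}\alpha_u^B(O_a)\,\rd u,\\
G^\rho(E)&:=\frac\ii2\sum_a\varepsilon_a^2\iint\operatorname{sgn}(u-u')\psi(u)\psi(u')\int\rho(\rd E')\,\ee^{\ii(u-u')\xi}\alpha^B_{u'}(O_a^*)\alpha^B_u(O_a)\,\rd u\,\rd u' .
\end{align*}
Note that $L_a(E,E')^*=L_{\bar a}(E',E)$. We write $\cL_b$ for the case $\rho=\gamma\otimes\gamma$.

\begin{proposition}[Lindblad equation]\label{prop:Lind}
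If $A$ is $M$-regular, then $\wo_t(A)$ is Lipschitz in $t\ge-s$ and
\begin{equation}\label{eq:master}
\frac{\rd}{\rd t}\wo_t(A)=\wo_t\Big(\ii[H_B,A]+\lambda^2\sum_{b\subset B}\cL_bA\Big)+\cO\Big(\lambda^2|B|M\big(\delta+s^C\mathbf 1_{t\le s^2}\big)\Big).
\end{equation}
\end{proposition}
\begin{proof}
We estimate the derivative at finite $n,L$ and pass to the limit in integrated form. Write $V_b(u)=\alpha_u(V_b)$ and
\[
V_b^\sharp(u):=\alpha_s\big(U(t+s,t+u)V_bU(t+s,t+u)^*\big).
\]
The coupling vanishes at the final time $t+s$, so
\begin{equation}\label{eq:exact}
\frac{\rd}{\rd t}\langle A\rangle_t=\langle\ii[H_S,A]\rangle_t-\lambda\sum_b\int_{-t}^s\chi'(u)\,\langle\ii[V_b^\sharp(u),A]\rangle_t\,\rd u .
\end{equation}
Replacing $H_S$ by $H_B$ costs a surface term $\cO(\lambda^3|B|M)$.

\emph{Localization.} Let $X_b$ be the ball of radius $s^3$ around $b$. Subtract from $A$ the observable obtained by taking the normalized trace over the spins in $X_b$ and setting the energies in $X_b$ to zero. Call the difference $A^{[b]}$. Telescoping Definition~\ref{def:reg}~(i) gives $\|A^{[b]}\|_\delta\le s^CM$. In the same way $\|A\|\le2|B|M$ after subtracting a constant. By \eqref{eq:LR}, we may replace $A$ by $A^{[b]}$, and back, in commutators with $V_b^\sharp(u)$ or $V_b(u)$, $0\le u\le s$. The errors are negligible after summing over $b$. Only bonds within distance $s^3$ of $B$ remain.

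\emph{Expansion.} Duhamel's formula and \eqref{eq:LR} give, in the seminorm $\nn\cdot$ and for $-s^2\le u\le s$,
\begin{equation}\label{eq:expand}
V_b^\sharp(u)=V_b(u)-\ii\lambda\sum_{b'\subset X_b}\int_u^s\chi(u')[V_{b'}(u'),V_b(u)]\,\rd u'+\cO(\lambda^2s^C).
\end{equation}
Likewise $\widetilde V_b^\sharp(u)=\widetilde V_b(u)+\cO(\lambda s^C)$ for an independent copy. Insert \eqref{eq:expand} into \eqref{eq:exact}. After applying $\alpha_{-s}$, we obtain words with one or two letters. Their coefficients are products of $\alpha_{-s}(A^{[b]})$, spin operators and factors $\ee^{\ii vh_x}$ with $|v|\le s$. They are thus controlled in $\|\cdot\|_{1/s}$, and we apply \eqref{eq:memory} and Proposition~\ref{prop:decay} with $\eta=1/s$.

For the words with one letter, the times $t'=t+u'$ with $u'<-s^2$ contribute $\cO(s^C\ee^{-s/2}M)$ to \eqref{eq:memory}. For the remaining times we replace $\widetilde V_b^\sharp(u')$ by $\widetilde V_b(u')$. For the words with two letters, the term \eqref{eq:memory} is $\cO(\lambda s^CM)$, and only the direct pairing is left. It requires $b'=b$. By the Jacobi identity, the contribution of $b$ to \eqref{eq:exact} is therefore
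\begin{equation}\label{eq:second}
\lambda^2\iint\chi'(u)\chi(u')\,\big\langle\mathcal T_b(u\wedge u',u\vee u')\big\rangle_t\,\rd u\,\rd u'+\cO(\lambda^3s^CM),
\end{equation}
where $u,u'\in[-\min(t,s^2),s]$ and $\mathcal T_b(u',u)$ is the $n\to\infty$ limit of $\E[V_b(u'),[V_b(u),A]]$. In all cases \eqref{eq:second} is $\cO(\lambda^2s^CM)$.

\emph{Complete positivity.} Now let $b$ be interior and $t>s^2$. With $O_a(u)=\alpha_u^B(O_a)$, \eqref{eq:letters} gives
\begin{align*}
\mathcal T_b(u',u)(E)=\sum_a\varepsilon_a^2\int\gamma^{\otimes2}(\rd E')\Big(&\ee^{\ii(u-u')\xi}O_a(u')^*\big(O_a(u)A(E)-A(E')O_a(u)\big)\\
&-\ee^{-\ii(u-u')\xi}\big(O_a(u)^*A(E')-A(E)O_a(u)^*\big)O_a(u')\Big).
\end{align*}
For $0\le u\le s$ and $x\in b$, both inner brackets are $\cO(M)$ in the strip $|\Im E_x'|\le\delta$, by Definition~\ref{def:reg}. A contour shift yields
\begin{equation}\label{eq:Tdecay}
\|\mathcal T_b(u',u)\|\lesssim M\ee^{-\delta|u-u'|}.
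\end{equation}
Moreover $|\chi'(u)\chi(u')+\frac12\psi(u)\psi(u')|\lesssim s^{-2}|u-u'|\,\mathbf 1_{[0,s]}(u)$. Up to an error $\cO(\lambda^2Ms^{-1}\delta^{-2})=\cO(\lambda^2M\delta)$, the main term of \eqref{eq:second} is thus $\lambda^2$ times the expectation of
\[
-\iint_{u'<u}\psi(u)\psi(u')\,\mathcal T_b(u',u)\,\rd u\,\rd u'=\cL_bA .
\]
For the last identity, split the double commutator into its parts symmetric and antisymmetric in $u,u'$. They give the first and the second term of \eqref{eq:Lind}.

The same formula and \eqref{eq:Tdecay} show that $\|\cL_bA\|\lesssim M/\delta$ for every $b\subset B$. Together with the crude bound on \eqref{eq:second}, this handles the times $t\le s^2$ and the $\cO(\lambda^3s^3|B|)$ remaining bonds that are not interior.
\end{proof}

\subsection{Step (iii): The $H$-theorem}\label{sec:3}
We first blur the energies. Let $R=\log(1/\lambda)$, identify $\T=[-R,R)$ with $\R/2R\Z$, and let $\nu$ be the law of an $\mathcal N(0,1+\delta^2)$ variable modulo $2R$. For a bounded function $K$ on $\T^B$ with values in the spin operators of $B$, extended periodically, put
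\[
\mathsf t(K):=\int\av{K(y)}\,\nu^{\otimes B}(\rd y),\qquad K^\delta(E):=\int K(E+\delta\zeta)\,\gamma^{\otimes B}(\rd\zeta).
\]
Then $\|K^\delta\|_\delta\le2\|K\|$. Define the density $\sigma_t^0$ by $\mathsf t(\sigma_t^0K)=\wo_t(K^\delta)$.

Next we regularize in many frames at once. Let $\fp=\lambda^{10d}$. Let $\mathsf E_x$ be the normalized trace over the spin at $x$ combined with the $\nu$-average over $y_x$. Let $\mathsf A$ be the arithmetic mean of the conditional expectations
\[
\mathsf E_{x,u}:=\alpha^B_u\,\mathsf E_x\,\alpha^B_{-u},\qquad x\in B,\quad u\in[0,s]\cap\fp\Z .
\]
Their number is bounded by a power of $\lambda^{-1}$. We set
\[
\mathsf J:=(1-\fp)\sum_{k\ge0}\fp^k\mathsf A^k,\qquad\sigma_t:=\mathsf J\sigma_t^0,\qquad K_t:=\log\sigma_t,\qquad\cH_\lambda(t):=\frac{\mathsf t(\sigma_tK_t)}{|B|}\ge0 .
\]

\begin{lemma}[Regularity of the logarithm]\label{lem:log}
With $M=CR^2$, we have $\|K_t\|\le M|B|$ and $\|K_t-\log\mathsf E_{x,u}\sigma_t\|\le M$ for all $x,u$ as above. In particular, $K_t$ satisfies both conditions of Definition~\ref{def:reg} in the supremum norm with constant $\cO(M)$, and $K_t^\delta$ is $\cO(M)$-regular.
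\end{lemma}
\begin{proof}
Since $\sigma=(1-\fp)\sigma^0+\fp\mathsf A\sigma$, we have $\sigma\ge\lambda^C\mathsf E_{x,u}\sigma$. The smoothing kernel is $\cO(\delta^{-1})$ and the density of $\nu$ is at least $c\,\ee^{-R^2/2}$. Hence $\sigma^0$ is at most $C\delta^{-1}\ee^{R^2/2}$ times its average over $y_x$. This average commutes with $\mathsf J$, so the same holds for $\sigma$. A positive operator is at most $D^2$ times its normalized partial trace over one spin, in any frame. Altogether
\[
\ee^{-M}\mathsf E_{x,u}\sigma\le\sigma\le\ee^M\mathsf E_{x,u}\sigma .
\]
Iterating over $x$ with $u=0$ gives $\ee^{-M|B|}\le\sigma\le\ee^{M|B|}$. The two bounds follow from the operator monotonicity of the logarithm. Now $\log\mathsf E_{x,u}\sigma$ is independent of $y_x$ and commutes with $\alpha_u^B(O)$ for $O$ at $x$. Times $u$ between grid points cost $\cO(\fp\|K_t\|)=\cO(1)$.
\end{proof}

Let $y,y'\in\T^B$ agree outside $b$. Let $\sigma_j$ and $\sigma_i'$ be the eigenvalues of $\sigma_t(y)$ and $\sigma_t(y')$, and let $L_{ij}$ be the matrix elements of $L_a(y,y')$ from the first eigenbasis to the second. We write $\int_*$ for $D^{-|B|}\sum_{ij}$ followed by the $\nu$-integrals over $y$ and the two new coordinates of $y'$. The \emph{entropy production} is
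\[
\cD(t):=\frac1{|B|}\sum_{b\subset B}\sum_a\varepsilon_a^2\,\cD_{b,a}(t),\qquad\cD_{b,a}:=\frac12\int_*|L_{ij}|^2(\sigma_j-\sigma_i')(\log\sigma_j-\log\sigma_i')\ge0 .
\]
From now on $t\le\lambda^{-2-c_0}$, and $o(1)$ refers to $\lambda\to0$, uniformly in such $t$ and in $\varepsilon$.

\begin{proposition}[$H$-theorem]\label{prop:H}
We have
\begin{equation}\label{eq:Hthm}
\cH_\lambda(t)+\lambda^2\int_{-s}^t\cD(t')\,\rd t'=\cH_\lambda(-s)+o(1).
\end{equation}
\end{proposition}
\begin{proof}
For a signed density on $\R^2$ put $|\rho|_*:=\sup_e\int|\rho(z,e-z)|\,\rd z$. Plancherel's theorem in $\xi$ gives the operator inequality
\begin{equation}\label{eq:planch}
\int|\rho|(\rd E')\,L_a^*L_a\le2\pi|\rho|_*\int\psi(u)^2\alpha_u^B(O_a^*O_a)\,\rd u\lesssim|\rho|_* .
\end{equation}

We first check that reduction modulo $2R$ is harmless. Let $\pi_R(E)$ be the probability that $|E+\delta\zeta|\ge R$. The observable $A=\sum_{x\in B}\pi_R(E_x)$ is $\cO(1)$-regular and commutes with all spins. Dropping the negative term in \eqref{eq:Lind}, we get $\cL_bA\le C\ee^{-R^2/9}$ from \eqref{eq:planch}. Also $\int\pi_Rf\,\rd\gamma\lesssim\ee^{-R^2/9}$. Hence \eqref{eq:master} gives
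\begin{equation}\label{eq:tail}
\wo_t(\pi_R(E_x))\lesssim\delta\lambda^{-c_0}.
\end{equation}

By Proposition~\ref{prop:Lind} applied to the smoothing kernel, $\sigma_t$ is Lipschitz in $t$ in the supremum norm. It is bounded below, so the chain rule applies: $|B|\cH_\lambda'(t)$ is the derivative of $\wo_t(A)$ with $A$ frozen at $(\mathsf JK)^\delta$, $K=K_t$. We have $\|\mathsf JK-K\|\le2\fp|B|M\lesssim\lambda^7M$. Lemma~\ref{lem:log} and \eqref{eq:master} therefore yield
\begin{equation}\label{eq:Hder}
|B|\cH_\lambda'(t)=\mathsf t\big(\sigma_t^0\,\ii[H_B,K]\big)+\lambda^2\sum_{b\subset B}\wo_t(\cL_bK^\delta)+\cO\Big(\lambda^2|B|M\big(\delta+s^C\mathbf 1_{t\le s^2}\big)\Big).
\end{equation}

It remains to move the smoothing past $\cL_b$. We claim that
\begin{equation}\label{eq:rho}
\|\cL_b^\rho K\|\lesssim M\Big(|\rho|_*+\int_{-s}^s\Big|\int\ee^{\ii vE_b'}\rho(\rd E')\Big|\,\rd v\Big).
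\end{equation}
The first integrand in \eqref{eq:Lind} is the Hermitian part of $L_a^*N_a$, where
\[
N_a=\big(K(E')-K(E)\big)L_a+[K(E),L_a].
\]
By Lemma~\ref{lem:log} and Plancherel's theorem, $\int|\rho|\,N_a^*N_a\lesssim M^2|\rho|_*$. The operator Cauchy--Schwarz inequality and \eqref{eq:planch} give the first term of \eqref{eq:rho}. The second term bounds $[G^\rho,K]$, since $[\alpha_{u'}^B(O_a^*)\alpha^B_u(O_a),K]=\cO(M)$ and $\int\psi(u)\psi(u+v)\,\rd u\le1$.

The phases in \eqref{eq:Lind} depend only on $E'-E$. Hence
\[
\cL_b[K(\cdot+\delta\zeta)](E)=(\cL_b^{\rho_\zeta}K)(E+\delta\zeta),
\]
where $\rho_\zeta$ is $\gamma\otimes\gamma$ shifted by $\delta(\zeta_x,\zeta_{x'})$. The density of $\nu$ on $[-R,R)$ differs from that of $\mathcal N(0,1+\delta^2)$ by $\cO(\ee^{-R^2/4})$ in $L^1\cap L^\infty$. So for $\rho=\rho_\zeta-\nu\otimes\nu$, the bracket in \eqref{eq:rho} is $\cO(\delta(1+|\zeta_x|+|\zeta_{x'}|))$, and for $\rho=\nu\otimes\nu$ it is $\cO(1)$. We use \eqref{eq:tail} for the event that $E+\delta\zeta$ leaves $[-R,R)$ on $b$, and obtain
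\[
\wo_t(\cL_bK^\delta)=\mathsf t\big(\sigma_t^0\,\cL_b^{\nu\otimes\nu}K\big)+\cO(M\delta\lambda^{-c_0}).
\]
Since $\mathsf t(|\sigma_t-\sigma_t^0|)\le2\fp$, we may replace $\sigma_t^0$ by $\sigma_t$ here and in \eqref{eq:Hder}. Then all commutator terms vanish, because $\sigma_t$ commutes with $K$. What is left for the bond $b$ is
\[
\sum_a\varepsilon_a^2\int_*|L_{ij}|^2\sigma_j(\log\sigma_i'-\log\sigma_j)=-\sum_a\varepsilon_a^2\cD_{b,a},
\]
by the symmetry $(a,y,y')\leftrightarrow(\bar a,y',y)$. After time integration the errors add up to $\cO(M\delta\lambda^{-2c_0})=o(1)$.
\end{proof}

Let $\cH(\omega)$ be the specific relative entropy of a translation invariant state with respect to the product of normalized traces and $\gamma$ (Appendix~\ref{app:facts}). By monotonicity and superadditivity of relative entropy,
\begin{equation}\label{eq:Hinit}
\cH_\lambda(-s)\le\cH(\omega_0\circ\alpha_{-s})\le\log D+\int f\log f\,\rd\gamma .
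\end{equation}
In the other direction, let $F$ be a self-adjoint, uniformly continuous observable on a cube $X$. Apply the entropy inequality for $\sigma_t$ to the sum of disjoint translates of $F$ in $B$. With \eqref{eq:tail} and \eqref{eq:undress} this gives
\begin{equation}\label{eq:lsc}
\frac1{|X|}\Big(\omega_t(F)-\log\int\av{\ee^F}\,\rd\gamma^{\otimes X}\Big)\le\cH_\lambda(t)+o(1).
\end{equation}
In particular, if $\omega_t\to\omega$ along a sequence with $\lambda\to0$, then $\cH(\omega)\le\liminf\cH_\lambda(t)$.

\subsection{Step (iv): Lower bounds on the entropy production}\label{sec:4}
Let $X$ be a local spin operator. Let $\phi(E,E')$ be a smooth, compactly supported function of finitely many coordinates of $E$, including those on $b$, and of the two new coordinates of $E'$. We call
\begin{equation}\label{eq:Y}
Y(E):=\int_\R\rd v\int\gamma^{\otimes2}(\rd E')\Big(\phi(E,E')\ee^{\ii v\xi}X\alpha_v(O_a)-\phi(E',E)\ee^{-\ii v\xi}\alpha_v(O_a)X\Big)
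\end{equation}
a \emph{test observable of type $a$}. The inner integral decays faster than any power of $v$. We also need the rate observables
\[
\Gamma_a(E):=\int_\R\ee^{-v^2+\ii vE_b}\alpha_v(O_a^*)O_a\,\rd v,\qquad\text{for which}\quad\omega_{\beta,\mu}(\Gamma_a)=r_a .
\]

\begin{lemma}\label{lem:lower}
Let $t\ge0$. For each test observable $Y$ of type $a$,
\begin{equation}\label{eq:Ybound}
\int\psi(u)^2|\omega_{t+u}(Y)|\,\rd u\le C_Y\,\varepsilon_a^{-1}\cD(t)^{1/2}+o(1).
\end{equation}
Uniformly for real numbers $\vartheta_a$ in a bounded set,
\begin{equation}\label{eq:Dlower}
\varepsilon^{-2}\cD(t)\ge\Re\sum_{a:\,m_a\ne0}\int\psi(u)^2\omega_{t+u}\big(\vartheta_a\Gamma_a-(\ee^{\vartheta_a}-1)\Gamma_{\bar a}\big)\,\rd u-o(1).
\end{equation}
Finally,
\begin{equation}\label{eq:charge}
\omega_t(\fq)-\omega_0(\fq)=\lambda^2\varepsilon^2\int_0^t\Big(\sum_am_a\omega_{t'}(\Gamma_a)+o(1)\Big)\rd t'+o(1).
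\end{equation}
\end{lemma}
\begin{proof}
Translate $Y$ to an interior bond $b$. For a measurable function $z$ with $|z(u)|\le1$ let
\[
Z(y,y'):=\phi(y,y')\int\psi(u)z(u)\ee^{-\ii u\xi}\alpha_u^B(X)\,\rd u,\qquad\xi=y_b'-y_b .
\]
We use $(\sigma-\sigma')(\log\sigma-\log\sigma')\ge2(\sigma-\sigma')^2/(\sigma+\sigma')$, Cauchy--Schwarz, and \eqref{eq:planch} for $Z$ and $Z^*$:
\[
\Big|\int_*Z_{ji}L_{ij}(\sigma_j-\sigma_i')\Big|^2\le\cD_{b,a}\int_*|Z_{ji}|^2(\sigma_j+\sigma_i')\le C_Y\cD_{b,a}.
\]
The integral on the left is that of $\av{\sigma_t(y)ZL_a-\sigma_t(y')L_aZ}$. Write the time variable in $L_a$ as $u+v$. Integrating over the two new energies in the first term, and over the two old ones in the second, produces rapid decay in $v$, uniformly in $\lambda$. At a cost $o(1)$ we may therefore replace $\psi(u+v)$ by $\psi(u)$, $\nu$ by $\gamma$, $\alpha^B$ by $\alpha$ and, using \eqref{eq:tail}, $\sigma_t$ by $\wo_t$. The result is $\int\psi(u)^2z(u)\wo_t(\alpha_uY)\,\rd u$. Now use \eqref{eq:undress}, optimize over $z$, and average over the interior bonds parallel to $b$. This proves \eqref{eq:Ybound}.

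Put $J_{b,a}:=\int_*|L_{ij}|^2\sigma_j=\mathsf t\big(\sigma_t\int L_a^*L_a\,\rd\nu^{\otimes2}\big)$. The same replacements show that, for interior $b$,
\begin{equation}\label{eq:J}
J_{b,a}=\wo_t\Big(\int L_a^*L_a\,\rd\gamma^{\otimes2}\Big)+o(1)=\int\psi(u)^2\omega_{t+u}(\Gamma_a)\,\rd u+o(1).
\end{equation}
By symmetry, $\int_*|L_{ij}|^2\sigma_i'=J_{b,\bar a}$ and
\[
\sum_{m_a\ne0}\cD_{b,a}=\sum_{m_a\ne0}\int_*|L_{ij}|^2\Big(\sigma_j\log\frac{\sigma_j}{\sigma_i'}-\sigma_j+\sigma_i'\Big).
\]
The bracket is at least $\vartheta_a\sigma_j-(\ee^{\vartheta_a}-1)\sigma_i'$, which gives \eqref{eq:Dlower}. The observable $Q_B=\sum_{x\in B}\fq_x$ is $\cO(1)$-regular and commutes with $H_B$ and $G^\rho$. Moreover, $\cL_bQ_B=\varepsilon^2\sum_am_a\int L_a^*L_a\,\rd\gamma^{\otimes2}$. Thus \eqref{eq:charge} follows from \eqref{eq:master}, \eqref{eq:undress} and \eqref{eq:J}.
\end{proof}

The test observables characterize equilibrium. The following lemma is proved in Appendix~\ref{app:KMS}.

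\begin{lemma}\label{lem:KMS}
Let $\omega$ be a translation invariant state with $\omega(|E_0|)<\infty$. If $\omega(Y)=0$ for all test observables with $m_a=0$, then almost every ergodic component of $\omega$ is a $(\beta,\mu)$-Gibbs state for some $\beta\in\R$ and $\mu\in[-\infty,\infty]$. If $\omega(Y)=0$ for all types, then one can take $\mu=0$.
\end{lemma}

\subsection{Prethermalization and thermalization: Proof of Theorem~\ref{thm:main}}\label{sec:5}
The bounds \eqref{eq:plateau} were proved in Section~\ref{sec:1}. Suppose that $\varphi$ is the only translation invariant equilibrium state of the conserved density $A$. Since $\alpha$ commutes with the dynamics generated by $A$, it maps KMS states of that dynamics to KMS states. So $\omega_0$ is stationary for $\alpha$. Let $\omega$ be a limit point of $\omega_t$ as $\lambda\to0$ and $\lambda^2t\to0$, with spin marginal $\omega_S$. By \eqref{eq:plateau} and its version for $\ee^{\ii kE_0}$, we have $\omega_S(A)=\varphi(A)$, and $E_0$ has law $f\gamma$. By \eqref{eq:split} and \eqref{eq:Hthm}, \eqref{eq:Hinit}, \eqref{eq:lsc},
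\[
\cH(\omega_S)+\int f\log f\,\rd\gamma\le\cH(\omega)\le\cH(\omega_0)=\cH(\varphi)+\int f\log f\,\rd\gamma .
\]
The variational principle gives $\omega_S=\varphi$. This proves (a).

For (b), \eqref{eq:Hthm} and \eqref{eq:Hinit} give $\lambda^2\int_0^{T/\lambda^2}\cD\lesssim1$. By \eqref{eq:Ybound} and Cauchy--Schwarz,
\begin{equation}\label{eq:Yav}
\frac1T\int_0^T|\omega_{\tau/\lambda^2}(Y)|\,\rd\tau\le\frac{C_Y}{\varepsilon_a\sqrt T}+o(1).
\end{equation}
By \eqref{eq:UI}, all states $\omega_t$ lie in a compact set of translation invariant states with integrable energies. Lemma~\ref{lem:KMS} and compactness provide, for each $\eta>0$, finitely many test observables $Y_k$ with $m_a=0$ such that
\[
\operatorname{dist}(\omega,\cG_Q)\le\eta+C_\eta\sum_k|\omega(Y_k)|
\]
on this set. The same holds for $\cG$ if all types are admitted. Both claims follow from \eqref{eq:Yav}.\qed

\subsection{Golden rule equation: Proof of Theorem~\ref{thm:MRD}}\label{sec:6}
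Write $t(\theta)=\theta/(\lambda\varepsilon)^2$. Every sequence of parameters has a subsequence along which:
\begin{itemize}
\item $\omega_{t(\theta)}(\fq)$ converges locally uniformly to a Lipschitz function $\bar q(\theta)$, by \eqref{eq:plateau};
\item $\cH_\lambda(t(\theta))$ converges pointwise to a function $\bar\cH(\theta)$, by \eqref{eq:Hthm} and Helly's theorem;
\item $\omega_{t(\theta)}\,\rd\theta$ converges weakly to $\bar\omega_\theta\,\rd\theta$ on bounded intervals, by \eqref{eq:UI}.
\end{itemize}
For almost every $\theta$, the translation invariant state $\bar\omega_\theta$ has densities $z(\theta):=(e_0,\bar q(\theta))$. It satisfies $\cH(\bar\omega_\theta)\le\bar\cH(\theta)$ by \eqref{eq:lsc}. By \eqref{eq:Yav} with $T\sim\varepsilon^{-2}$ and Lemma~\ref{lem:KMS}, its ergodic components are Gibbs states. Finally, \eqref{eq:charge} gives
\begin{equation}\label{eq:qbar}
\bar q\,'(\theta)=\sum_am_a\bar\omega_\theta(\Gamma_a).
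\end{equation}

We work on a bounded time interval on which $z(\theta)$ stays in a compact subset of $\mathcal U$. Let $I(z)$ be the infimum of $\cH$ over translation invariant states with densities $z$. It is convex. On $\mathcal U$ it is the Legendre transform of the pressure, so there $\nabla I=(-\beta,\mu)$ and the Hessian is positive definite. Define the entropy deficit
\[
\Delta(\theta):=\bar\cH(\theta)-I(z(\theta)),
\]
which is nonnegative by \eqref{eq:lsc}.

Let $\pi_\theta$ be the ergodic decomposition of $\bar\omega_\theta$, and write the densities of a component $\omega'$ as $z(\theta)+z'$. Then $\int z'\,\rd\pi_\theta=0$. Since $\cH$ is affine,
\[
\Delta(\theta)\ge\int\big(I(z+z')-I(z)-\nabla I(z)\cdot z'\big)\,\rd\pi_\theta\ge c\int\min(|z'|,|z'|^2)\,\rd\pi_\theta .
\]
If $z'$ is small, the charge density of $\omega'$ is not extreme, so $\omega'$ is a Gibbs state with finite parameters. It then minimizes $\cH$ at its densities, and therefore also minimizes $\cH+\beta\fe-\mu\fq$ for the one-phase parameters belonging to $z+z'$. By uniqueness it is the Gibbs state with these parameters, and $\omega'(\Gamma_a)=r_a(z+z')$. Taylor's formula for small $z'$, and the boundedness of $\Gamma_a$ otherwise, give
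\[
|\omega'(\Gamma_a)-r_a(z)-\nabla r_a(z)\cdot z'|\lesssim\min(|z'|,|z'|^2).
\]
The linear term integrates to zero. Hence, for almost every $\theta$,
\begin{equation}\label{eq:closure}
|\bar\omega_\theta(\Gamma_a)-r_a(z(\theta))|\lesssim\Delta(\theta).
\end{equation}

Now use \eqref{eq:Dlower} in \eqref{eq:Hthm} with $\vartheta_a=-\mu m_a$, where $\mu=\mu(z(\theta))$. The initial state is stationary, so $\cH_\lambda(-s)\le\cH(\omega_0)=I(z(0))$. With \eqref{eq:qbar} we obtain
\[
\bar\cH(\theta)\le I(z(0))+\int_0^\theta\mu\,\bar q\,'\,\rd\theta'+\Re\int_0^\theta\sum_a(\ee^{-\mu m_a}-1)\,\bar\omega_{\theta'}(\Gamma_{\bar a})\,\rd\theta' .
\]
The first two terms add up to $I(z(\theta))$. Detailed balance gives
\[
\sum_a(\ee^{-\mu m_a}-1)r_{\bar a}=\sum_a(r_a-r_{\bar a})=0 .
\]
Thus \eqref{eq:closure} implies $\Delta(\theta)\lesssim\int_0^\theta\Delta$, and $\Delta=0$ by Gronwall's lemma.

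By \eqref{eq:qbar} and \eqref{eq:closure}, $\bar q$ solves the autonomous equation as long as $z(\theta)$ stays in $\mathcal U$. Hence $\bar q=q$ on $[0,\Theta)$. For fixed $\theta<\Theta$, every limit point $\omega$ of $\omega_{t(\theta)}$ has densities $z(\theta)$, and $\cH(\omega)\le\bar\cH(\theta)=I(z(\theta))$ by \eqref{eq:lsc}. By the variational principle and uniqueness, its spin marginal is that of $\omega_{\beta(\theta),\mu(\theta)}$. This proves \eqref{eq:conv}.\qed

\appendix
\section{Auxiliary results and additional proofs}\label{app}
\subsection{Standard facts}\label{app:facts}
\emph{Locality} \cite{NSY}. Let $U$ be the propagator, over a time $t$, of a uniformly bounded, possibly time dependent interaction of finite range plus arbitrary on-site terms. For operators $A$ and $A'$ with disjoint supports $X$ and $X'$,
\begin{equation}\label{eq:LR}
\|[UAU^*,A']\|\le C|X|\,\|A\|\,\|A'\|\,\ee^{C|t|-\operatorname{dist}(X,X')},
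\end{equation}
uniformly in the local dimension and the volume. We apply this on the event that $\|V_b\|\le\|W_b\|\le3$ for all $b$. Its probability tends to one as $n\to\infty$, so \eqref{eq:LR} holds in the seminorm $\nn\cdot$.

\emph{Entropy and equilibrium} \cite[Sect.~6.2]{BR}. The specific relative entropy $\cH(\omega)$ is the limit, and the supremum, of the relative entropy per site over cubes. It is affine and lower semicontinuous, and hence respects ergodic decompositions. It equals the supremum over $X,F$ of the left-hand side of \eqref{eq:lsc} with $\omega$ in place of $\omega_t$. If $\omega$ has spin marginal $\omega_S$ and one-site energy law $f\gamma$, superadditivity gives
\begin{equation}\label{eq:split}
\cH(\omega)\ge\cH(\omega_S)+\int f\log f\,\rd\gamma,
\end{equation}
with equality if the energies are independent of each other and of the spins. A translation invariant spin state is an \emph{equilibrium state} of a local interaction $A$ if it minimizes $\cH(\omega_S)+\omega_S(A)$. This is equivalent to the KMS condition at inverse temperature one for the dynamics generated by $A$. By \eqref{eq:split}, $(\beta,\mu)$-Gibbs states minimize $\cH(\omega)+\omega(\beta\fe-\mu\fq)$. Conversely, every minimizer has an equilibrium spin marginal and one-site energy law $\mathcal N(-\beta,1)$.

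\emph{Ergodic decomposition} \cite[Sect.~4.3]{BR}. We compactify each energy axis by one point. A translation invariant state is a unique mixture $\int\omega'\,\pi(\rd\omega')$ of ergodic ones. If $\overline A_j$ are spatial averages of observables $A_j$ over growing cubes, then
\begin{equation}\label{eq:erg}
\omega(Y\overline A_1\cdots\overline A_k)\longrightarrow\int\omega'(Y)\,\omega'(A_1)\cdots\omega'(A_k)\,\pi(\rd\omega').
\end{equation}

\subsection{Concentration of partial traces}\label{app:wick}
\begin{lemma}\label{lem:conc}
Fix $L$, and let $X$ be a finite product of observables, letters and propagators $U(t,t')$ or their adjoints. Then $\E\av X$ converges as $n\to\infty$, and $\nn{\av X_x-\E_x\av X_x}=0$.
\end{lemma}
\begin{proof}
The norms of the letters have Gaussian tails, uniformly in $n$. So the Dyson series in $V$ converges in every $L^p$, uniformly in $n$. Its coefficients $\ee^{\ii tH_0}$ are observables. Every observable can be approximated, boundedly and locally uniformly, by sums of tensor products of spin operators and functions of single energies. It therefore suffices to treat a word $X$ in letters and such tensor products. By interpolation, it suffices to prove the second claim in $L^2$.

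Apply Wick's formula. The covariance \eqref{eq:letters} is the tensor product of two one-site GUE covariances. Each pairing thus contributes a bounded spin factor times a product, over the sites, of the usual GUE amplitudes of the pairings induced there. In one normalized trace such an amplitude is $n^{-2g}$, where $g\ge0$ is the genus, times normalized traces of bounded continuous functions of $h$. This proves convergence.

In $\E\av{|\av X_x|^2}$, the site $x$ carries a product of two normalized traces, one from $X$ and one from $X^*$. If some pair joins them, the amplitude at $x$ is $\cO(n^{-2})$, while all other amplitudes are $\cO(1)$. The pairings in which no letter on a bond containing $x$ joins $X$ to $X^*$ sum exactly to $\E\av{|\E_x\av X_x|^2}$. The difference of these two expectations is $\|\av X_x-\E_x\av X_x\|_{L^2}^2$.
\end{proof}
After truncating $f$, which is allowed by the exponential moments of $h$, the lemma gives the limit $n\to\infty$ in \eqref{eq:state} and in the definition of $\wo_t$. The limit $L\to\infty$ exists because, by \eqref{eq:LR}, the evolution of a local observable is approximated by the evolution in a fixed box, uniformly in $L$.

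\subsection{Proof of Lemma~\ref{lem:KMS}}\label{app:KMS}
\emph{Reduction to ergodic states.} Let each $A_j$ be a local spin operator, possibly multiplied by a smooth compactly supported function of some energies. If the points $0,x_1,\dots,x_k$ are far apart, then $Y(A_1)_{x_1}\cdots(A_k)_{x_k}$ is close in norm to another test observable of the same type. So the left-hand side of \eqref{eq:erg} tends to zero. By the Stone--Weierstrass theorem, $\omega'(Y)=0$ for almost every component. Countably many $Y$ are dense among the test observables, so we may assume that $\omega$ is ergodic. Put $\beta:=-\omega(E_0)$.

\emph{The energies.} The identity is a linear combination of the $O_a$ with $m_a=0$. With the identity in place of $O_a$, the $v$-integral in \eqref{eq:Y} imposes $\xi=0$. Take $\phi=\phi_0(E)\phi_1(E'_x,E'_{x'})$, let $\phi_1\uparrow1$, and absorb the positive Gaussian density of $E_b$ into $\phi_0$. We get
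\[
\omega(X\phi_0)=\omega(X\,\Pi_b\phi_0),
\]
where $\Pi_b$ averages over $(E_x,E_{x'})$ with respect to $\gamma^{\otimes2}$ conditioned on $E_b$. This extends to bounded continuous $\phi_0$. For $\phi_0=\ee^{\ii k\cdot E}$ it says that $\ee^{|k|^2/2}\omega(X\ee^{\ii k\cdot E})$ is unchanged when $k_x$ and $k_{x'}$ are replaced by their mean. Repeated averaging over the bonds of a cube makes $k$ constant on that cube in the limit. As the cube grows, the mean energy in it tends to $-\beta$ by the ergodic theorem. Therefore
\[
\omega(X\ee^{\ii k\cdot E})=\omega(X)\,\ee^{-|k|^2/2-\ii\beta\sum_xk_x}.
\]
The energies are thus independent $\mathcal N(-\beta,1)$ variables, independent of the spins.

\emph{The KMS condition.} For a quasi-local spin operator $O$ and $k\in C_c^\infty(\R)$, let
\[
O[k]:=\int\Big(\int k(\xi)\ee^{\ii v\xi}\,\rd\xi\Big)\alpha_v(O)\,\rd v .
\]
We call such operators \emph{band-limited}. They form a $*$-algebra of entire elements for $\alpha$, and $\alpha_{\ii\beta}(O[k])=O[\ee^{\beta\xi}k]$. In \eqref{eq:Y}, take $\phi$ depending only on the energies on $b$, and exchange $E$ and $E'$ in the second term. The two terms then carry the weights $\ee^{-\beta E_b}$ and $\ee^{-\beta E_b'}$, whose ratio is $\ee^{\beta\xi}$. Every $k\in C_c^\infty$ arises from some $\phi$ by integrating out all variables except $\xi$. Hence $\omega(Y)=0$ means that
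\begin{equation}\label{eq:KMS}
\omega(OX)=\omega\big(X\alpha_{\ii\beta}(O)\big)\qquad\text{for all spin operators }X
\end{equation}
when $O=O_a[k]$. Property \eqref{eq:KMS} is stable under sums and products of the operators $O$.

The spectrum of $\fq$ consists of consecutive integers. So any two spin configurations in a cube with equal charge are connected by charge conserving moves on bonds. The operators $O_a[k]$ with $m_a=0$, on all bonds, thus generate an $\alpha$-invariant algebra that is dense in the neutral operators, i.e., those commuting with $Q$. Both sides of \eqref{eq:KMS} for $O[k]$ are norm continuous in $O$. It follows that \eqref{eq:KMS} holds for all neutral band-limited operators. If $\omega(Y)=0$ for all types, or if $\fq=0$, it holds for all band-limited operators, and $\omega$ is a $(\beta,0)$-Gibbs state. If $\omega(\fq)\in\{0,q_{\max}\}$, then \eqref{eq:KMS} is the KMS condition in the extreme charge sector, and $\mu=\mp\infty$.

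\emph{The chemical potential.} Let $0<\omega(\fq)<q_{\max}$, and let $X_\pm$ be band-limited with $[Q,X_\pm]=\pm X_\pm$. Apply \eqref{eq:KMS} to $X_+(X_-)_x$ and $XX'_x$, and average over $x$. Ergodicity gives
\[
\omega(X_+X)\,\omega(X_-X')=\omega\big(X\alpha_{\ii\beta}(X_+)\big)\,\omega\big(X'\alpha_{\ii\beta}(X_-)\big).
\]
Since $\omega(\fq)<q_{\max}$, we can choose $X_-$ with $\omega(X_-X_-^*)>0$. Take $X'=X_-^*$. Then the last factor is nonnegative. For $\beta=0$ this is clear. For $\beta\ne0$, \eqref{eq:KMS} and Liouville's theorem show that $\omega$ is $\alpha$-invariant on neutral operators, so the factor equals $\omega(|\alpha_{\ii\beta/2}(X_-)|^2)$. Thus, for all $X_+$ and $X$,
\begin{equation}\label{eq:KMSmu}
\omega(X_+X)=\ee^{\mu}\,\omega\big(X\alpha_{\ii\beta}(X_+)\big)
\end{equation}
with a constant $\ee^\mu\ge0$. The constant is positive, because $\omega(\fq)>0$ implies $\omega(X_+X_+^*)>0$ for some $X_+$. Taking adjoints gives \eqref{eq:KMSmu} for $X_-$ with $\ee^{-\mu}$. The band-limited operators of charge $0$ and $\pm1$ generate a dense invariant $*$-algebra. Hence the spin marginal is a KMS state for $\beta\Phi-\mu\fq$.\qed

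\end{document}
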